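\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\M}{\operatorname{M}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Kakeya maximal estimates for complex lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kakeya maximal conjecture for real lines has recently been resolved. For complex lines in $\C^n$ the real result gives a bound on $L^{2n}$, whereas the conjectured exponent is $n$. For $n\ge3$ this exponent has been reached only in multilinear form, where the complex structure reduces the transversality of two dimensional tubes to a single $n\times n$ determinant. In this paper we use the quaternionic Monge--Amp\`ere equation to prove the Kakeya and Nikodym maximal conjectures for complex lines in every dimension, with the bound $(\log 1/\delta)^2$. We also obtain the optimal power of $\delta$ for normals to complex hypersurfaces of constant rank, and the critical Lebesgue exponent for complex $k$-planes.
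\end{abstract}

\maketitle

\section{Introduction}

The Kakeya maximal function in $\R^n$ assigns to each direction the largest average of $|f|$ over a tube of length $1$ and radius $\delta$ in that direction. The Kakeya maximal conjecture asserts that its norm on $L^n$ is $O(\delta^{-\epsilon})$ for every $\epsilon>0$. C\'ordoba \cite{Co} proved this for $n=2$. Partial results in higher dimensions were obtained by Bourgain \cite{B}, Wolff \cite{Wo}, Katz and Tao \cite{KT} and many others, and the finite field version was settled in \cite{D, EOT}. After the work of Wang and Zahl \cite{WZ} on Kakeya sets in $\R^3$, the case $n=3$ was proved in a preprint of OpenAI \cite{O1}. A later preprint \cite{O2} proves the local smoothing conjecture, which implies the Kakeya maximal conjecture, in all dimensions.

Less is known when real lines are replaced by complex lines. For $0<\delta\le 1/2$, $a\in\C^n$ and a unit vector $v\in\C^n$, let
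\[
T_\delta(a,v)=\{a+\zeta v+y:\ \zeta\in\C,\ |\zeta|\le1,\ y\perp \C v,\ |y|\le\delta\}.
\]
This is a neighborhood of a two dimensional disc, and its volume is $\sim\delta^{2(n-1)}$. The complex Kakeya and Nikodym maximal functions are
\[
\cK_\delta f(v)=\sup_{a}\frac1{|T_\delta(a,v)|}\int_{T_\delta(a,v)}|f|,\qquad
\cN_\delta f(a)=\sup_{v}\frac1{|T_\delta(a,v)|}\int_{T_\delta(a,v)}|f|.
\]
Testing on a ball of radius $\delta$ shows that the estimate
\begin{equation}\label{conj}
\|\cK_\delta f\|_{L^p(S^{2n-1})}\le C_\epsilon\delta^{-\epsilon}\|f\|_{L^p(\C^n)}\qquad\text{for all }\epsilon>0
\end{equation}
requires $p\ge n$. The Kakeya maximal conjecture over $\C$ is the statement that \eqref{conj} holds with $p=n$. It is related to Fourier restriction to complex hypersurfaces in the same way as the real conjecture is related to restriction to the paraboloid.

For $n=2$ it follows from C\'ordoba's $L^2$ argument. For $n\ge3$ it has, as far as we know, remained open. A complex tube is a union of parallel real tubes, so the real result in $\R^{2n}$ gives \eqref{conj} for $p\ge2n$. For a set $E$ which fills a fraction $\lambda$ of a complex tube in every direction, this says $|E|\gtrsim\delta^{\epsilon}\lambda^{2n}$, while the conjecture asks for $|E|\gtrsim\delta^{\epsilon}\lambda^n$. The complex problem also has obstructions of its own. Katz, {\L}aba and Tao \cite{KLT} observed that the Heisenberg group $\{\Im z_3=\Im(z_1\overline{z_2})\}$ contains a large family of complex lines satisfying Wolff's axioms. Hence those axioms alone cannot give an exponent beyond $5/2$ in $\C^3$, and the main volume estimate of \cite{WZ} is false over $\C$.

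On the other hand, the multilinear theory over $\C$ is as good as the real one in \cite{BCT}. J. Lee and S. Lee \cite{LL} observed that the transversality of the real $2$-planes $\C v_1,\dots,\C v_n$, which is a $2n\times2n$ real determinant, equals
\begin{equation}\label{trans}
|\det(v_1,\dots,v_n)|^2 .
\end{equation}
The Brascamp--Lieb conditions of \cite{BBFL} then reduce to the nonvanishing of \eqref{trans}, and the multilinear estimates hold with the exponents of $\R^n$ instead of those of $\R^{2n}$. Our main result is that the same is true of the linear estimate.

\begin{theorem}\label{main}
Let $n\ge2$ and $0<\delta\le1/2$. There is a constant $C$, depending only on $n$, such that
\[
\|\cK_\delta f\|_{L^n(S^{2n-1})}+\|\cN_\delta f\|_{L^n(\C^n)}\le C\Big(\log\frac1\delta\Big)^2\|f\|_{L^n(\C^n)} .
\]
\end{theorem}

Interpolation with the trivial $L^1$--$L^\infty$ bound gives the whole conjectured range
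\[
\|\cK_\delta f\|_q\lesssim \delta^{-2(\frac np-1)}\Big(\log\frac1\delta\Big)^2\|f\|_p,\qquad 1\le p\le n,\quad q\le(n-1)p'.
\]
Some power of the logarithm is necessary when $p=n$, but we do not determine the best one. See Remark \ref{logrmk}.

The proof works with Hessians instead of tubes. We regard $\C^n$ as the subspace $\{w=0\}$ of $\mathbb H^n=\C^n_z\times\C^n_w$. Each complex line then has real codimension two in a quaternionic line. The Laplacians of a function $u$ along all quaternionic lines form a matrix whose real determinant is again a perfect power, and the resulting polynomial of degree $n$ polarizes to an extension of \eqref{trans}. For this $n$-linear form we prove an estimate by integration by parts. In \cite{LL} linear estimates are deduced from multilinear ones by the Bourgain--Guth argument, which does not reach the critical exponent. We instead choose $u$ by solving a determinant equation, so that $u\le -f$ within distance $\delta$ of $\C^n$. A Hessian of size $\delta^{-2}f$ has determinant $\delta^{-2n}f^n$, and the ball $\{|w|\le\delta\}$ has volume $\sim\delta^{2n}$. So the total mass of the determinant is $\lesssim\|f\|_n^n$. Since a set of codimension two is only logarithmically thin, $-u$ controls the integrals of $f$ over all complex lines at once.

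The idea of bringing the quaternionic Hessian and its determinant equation to this circle of problems is due to \cite{O2}, where it is used for the real wave equation. We know that work through its descriptions in \cite{Wa, Te}. No result of it is used here, but our intermediate steps may well have counterparts there, and we claim no priority for the device. The only substantial result we quote is Alesker's solution of the Dirichlet problem, which is recalled in Section 2. Section 3 contains the multilinear estimate. In Section 4 we prove Theorem \ref{main} and extend it to normals of complex hypersurfaces and to complex $k$-planes.

\section{Preliminaries}

In this section we recall the quaternionic Hessian and compute it for functions of $w$ alone. Unless stated otherwise, implicit constants depend only on $n$.

We identify $\C^n\times\C^n$ with $\R^{4n}$ and set
\[
I(z,w)=(iz,iw),\qquad J(z,w)=(-\overline w,\overline z),\qquad G=\{\mathrm{Id},I,J,IJ\}.
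\]
The maps $I,J$ are orthogonal, $I^2=J^2=-\mathrm{Id}$ and $IJ=-JI$. They are right multiplication by $i$ and $j$ when $(z,w)$ is identified with $z+jw\in\mathbb H^n$. Let $\cS$ be the space of real symmetric $4n\times4n$ matrices which commute with $I$ and $J$. For any real symmetric matrix $S$, the average
\[
S^\sharp=\frac14\sum_{g\in G}g^tSg
\]
belongs to $\cS$. The map $S\mapsto S^\sharp$ is the identity on $\cS$, preserves positive semidefiniteness, and does not increase the operator norm.

The eigenspaces of $A\in\cS$ are invariant under $I$ and $J$, so their dimensions are multiples of four. Thus the eigenvalues of $A$ can be listed as $\lambda_1,\dots,\lambda_n$, each repeated four times. The Moore determinant of $A$ is
\[
\M(A)=\lambda_1\cdots\lambda_n .
\]
Since $\sum_j\lambda_j^m=\frac14\tr A^m$, Newton's identities show that $\M$ is a homogeneous polynomial of degree $n$ on $\cS$. Clearly
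\begin{equation}\label{fourth}
\M(A)^4=\det A .
\end{equation}

\begin{definition}
The quaternionic Hessian of a smooth real valued function $u$ is $\cH u=(D^2u)^\sharp$. We call $u$ plurisubharmonic if $\cH u\ge0$ at every point.
\end{definition}

Plurisubharmonicity is always meant in this quaternionic sense, see \cite{A1}. If $v\in\C^n$ and $\xi=(v,0)$, the vectors $g\xi$, $g\in G$, are $(v,0)$, $(iv,0)$, $(0,\overline v)$ and $(0,i\overline v)$. Hence, for $\zeta,\sigma\in\C$,
\begin{equation}\label{line}
(\Delta_\zeta+\Delta_\sigma)\big[u(z+\zeta v,\,w+\sigma\overline v)\big]
=4\big\langle \cH u(z+\zeta v,\,w+\sigma\overline v)\,\xi,\xi\big\rangle .
\end{equation}

From now on $\Omega$ is the open ball of radius $10$ about the origin in $\R^{4n}$. We use the following theorem, which was extended to other domains in \cite{Z}. The operator in these references is $4^n\M(\cH u)$ in our notation.

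\begin{theorem}[Alesker \cite{A2}]\label{alesker}
Let $F\in C^\infty(\overline\Omega)$ be strictly positive. Then there is a plurisubharmonic $u\in C^\infty(\overline\Omega)$ such that $\M(\cH u)=F$ in $\Omega$ and $u=0$ on $\partial\Omega$.
\end{theorem}

Only the existence of $u$ is needed, and no bound on its derivatives. The next lemma uses an identity that also gives \eqref{trans}, namely
\begin{equation}\label{elem}
\det\begin{pmatrix}B&-D\\ D&B\end{pmatrix}=|\det(B+iD)|^2
\end{equation}
for real square matrices $B$ and $D$.

\begin{lemma}\label{cdet}
Let $\ell$ be a positive semidefinite Hermitian form on $\C^n$, and let $A_\ell$ be the matrix of the real quadratic form $(a,b)\mapsto\ell(a)+\ell(\overline b)$. Then $A_\ell\in\cS$ and $\M(A_\ell)=\det\ell$. In particular, the function
\[
\rho(z,w)=\log\frac{\delta^2+|w|^2}{101}
\]
is plurisubharmonic, and
\begin{equation}\label{Mrho}
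\M(\cH\rho)=\delta^2(\delta^2+|w|^2)^{-n-1}.
\end{equation}
\end{lemma}

\begin{proof}
The quadratic form is invariant under $I$ and $J$, so $A_\ell\in\cS$. By \eqref{elem} each of its two diagonal blocks has determinant $(\det\ell)^2$. Hence $\M(A_\ell)^4=(\det\ell)^4$ by \eqref{fourth}. Both $\M(A_\ell)$ and $\det\ell$ are nonnegative, so they are equal.

Let $L(b)=\sum\partial_{w_j}\partial_{\overline w_k}\rho\; b_j\overline{b_k}$. A direct computation gives
\[
L(b)=\frac{|b|^2}{\delta^2+|w|^2}-\frac{|\sum b_j\overline{w_j}|^2}{(\delta^2+|w|^2)^2}.
\]
This form has the eigenvalue $\delta^2(\delta^2+|w|^2)^{-2}$ once and the eigenvalue $(\delta^2+|w|^2)^{-1}$ with multiplicity $n-1$. For $\xi=(a,b)$ the second components of the vectors $g\xi$ are $b,ib,\overline a,i\overline a$. Since $D_w^2\rho(b,b)+D_w^2\rho(ib,ib)=4L(b)$, we have $\langle\cH\rho\,\xi,\xi\rangle=L(\overline a)+L(b)$. Thus $\cH\rho=A_\ell$ with $\ell(a)=L(\overline a)$, and \eqref{Mrho} follows.
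\end{proof}

\section{Multilinear estimates for plurisubharmonic functions}

In this section we show that the total mass of $\M(\cH u)$ controls the $L^n$ norm of $u$ near the subspace $\{w=0\}$. The algebraic facts below are known, see \cite{A1}, and we include their short proofs.

\subsection{Mixed determinants and transversality}
Let $\M(A_1,\dots,A_n)$ be the symmetric $n$-linear form on $\cS$ with $\M(A,\dots,A)=\M(A)$. For $A_2,\dots,A_n\in\cS$, define the symmetric matrix $C(A_2,\dots,A_n)$ by requiring
\begin{equation}\label{cof}
\tr\big(C(A_2,\dots,A_n)S\big)=\M(S^\sharp,A_2,\dots,A_n)
\end{equation}
for all real symmetric $S$. For $\xi\in\R^{4n}$ we set $P_\xi=(\xi\xi^t)^\sharp$.

\begin{lemma}\label{mixed}
{\rm (i)} If $A_1,\dots,A_n\in\cS$ are positive semidefinite, then $\M(A_1,\dots,A_n)\ge0$ and $C(A_2,\dots,A_n)\ge0$.

{\rm (ii)} If $u_2,\dots,u_n$ are smooth, the matrix $C=C(\cH u_2,\dots,\cH u_n)$ satisfies $\sum_{a}\partial_aC_{ab}=0$ for $1\le b\le4n$.
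\end{lemma}

\begin{proof}
The matrix $P_\xi$ has rank at most four, so $\det(A+tP_\xi)$ has degree at most four in $t$. By \eqref{fourth} the polynomial $\M(A+tP_\xi)$ has degree at most one. Taking the coefficient of $t^2$ and polarizing in $A$, we obtain
\begin{equation}\label{repeat}
\M(P_\xi,P_\xi,A_3,\dots,A_n)=0 .
\end{equation}
Consequently
\begin{equation}\label{rankone}
n!\,\M(P_{\xi_1},\dots,P_{\xi_n})=\M(P_{\xi_1}+\dots+P_{\xi_n})\ge0 .
\end{equation}
A positive semidefinite $A\in\cS$ is a sum of matrices $\xi\xi^t$, and so $A=A^\sharp$ is a sum of matrices $P_\xi$. Thus the first claim in (i) follows from \eqref{rankone}. The second follows by taking $S=\xi\xi^t$ in \eqref{cof}.

For (ii), fix $A_3,\dots,A_n\in\cS$. The function
\[
(\xi,\eta)\mapsto\M(P_\xi,P_\eta,A_3,\dots,A_n)=\langle C(P_\eta,A_3,\dots,A_n)\xi,\xi\rangle
\]
is symmetric and, by \eqref{repeat}, vanishes on the diagonal. Hence its gradient in $\xi$ also vanishes on the diagonal. That is,
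\begin{equation}\label{kernel}
C(P_\xi,A_3,\dots,A_n)\xi=0 .
\end{equation}
Let $e_1,\dots,e_{4n}$ be the standard basis. By the product rule, $\sum_a\partial_a(Ce_a)$ is the sum of
\[
\sum_a C\big((\partial_aD^2u_2)^\sharp,\cH u_3,\dots,\cH u_n\big)e_a
\]
and the similar terms for $u_3,\dots,u_n$. At a given point this term is a linear function of the symmetric tensor $D^3u_2$. On the tensor $\xi\otimes\xi\otimes\xi$ that linear function takes the value $C(P_\xi,\cH u_3,\dots,\cH u_n)\xi$, which is zero by \eqref{kernel}. Such tensors span all symmetric tensors of order three, so every term vanishes.
\end{proof}

\begin{remark}
If $\xi_j=(v_j,0)$, then $P_{\xi_j}=A_{\ell_j}$ with $\ell_j=\frac14|\langle\cdot,v_j\rangle_{\C^n}|^2$. So \eqref{rankone} and Lemma \ref{cdet} give
\[
4^n n!\,\M(P_{\xi_1},\dots,P_{\xi_n})=|\det(v_1,\dots,v_n)|^2 .
\]
Thus the mixed determinant extends the transversality \eqref{trans} of complex lines.
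\end{remark}

\subsection{$n$-linear estimate}
The following is the quaternionic form of an inequality of B{\l}ocki \cite{Bl}, whose argument we follow.

\begin{prop}\label{nlinear}
Let $u,\rho_1,\dots,\rho_n\in C^\infty(\overline\Omega)$ be plurisubharmonic and nonpositive, and suppose $u=0$ on $\partial\Omega$. Then
\[
\int_\Omega(-u)^n\M(\cH\rho_1,\dots,\cH\rho_n)\le n!\prod_{j=1}^n\|\rho_j\|_\infty\int_\Omega\M(\cH u).
\]
\end{prop}

\begin{proof}
For $0\le m\le n$ let
\[
\mathcal I_m=\int_\Omega(-u)^m\M(\cH\rho_1,\dots,\cH\rho_m,\cH u,\dots,\cH u),
\]
where $\cH u$ occurs $n-m$ times. It suffices to show $\mathcal I_m\le m\|\rho_m\|_\infty\mathcal I_{m-1}$ for $1\le m\le n$. Set
\[
C=C(\cH\rho_1,\dots,\cH\rho_{m-1},\cH u,\dots,\cH u),\qquad \mathcal Lg=\tr(CD^2g),
\]
again with $n-m$ copies of $\cH u$. Then $\mathcal I_m=\int(-u)^m\mathcal L\rho_m$ and $\mathcal I_{m-1}=\int(-u)^{m-1}\mathcal Lu$. By Lemma \ref{mixed} we have $C\ge0$, $\mathcal Lu\ge0$ and $\mathcal Lg=\operatorname{div}(C\nabla g)$. Let $\nu$ be the outer unit normal of $\partial\Omega$. Since $u=0$ there, Green's formula gives
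\[
\mathcal I_m=\int_\Omega\rho_m\,\mathcal L\big((-u)^m\big)-\int_{\partial\Omega}\rho_m\big\langle C\nabla\big((-u)^m\big),\nu\big\rangle .
\]
If $m\ge2$, the boundary term vanishes. If $m=1$, it equals $\int_{\partial\Omega}\rho_m|\nabla u|\langle C\nu,\nu\rangle$, because $\nabla u=|\nabla u|\nu$ on $\partial\Omega$. This is nonpositive. Furthermore,
\[
\mathcal L\big((-u)^m\big)=m(m-1)(-u)^{m-2}\langle C\nabla u,\nabla u\rangle-m(-u)^{m-1}\mathcal Lu\ge-m(-u)^{m-1}\mathcal Lu,
\]
where the first term is absent if $m=1$. As $\rho_m\le0$, it follows that
\[
\mathcal I_m\le m\int_\Omega(-\rho_m)(-u)^{m-1}\mathcal Lu\le m\|\rho_m\|_\infty\mathcal I_{m-1}.\qedhere
\]
\end{proof}

We apply this with every $\rho_j$ equal to the function $\rho$ in Lemma \ref{cdet}. On $\overline\Omega$ we have $\rho\le0$ and $|\rho|\lesssim\log(1/\delta)$. By \eqref{Mrho}, $\M(\cH\rho)$ is positive, and it is at least $2^{-n-1}\delta^{-2n}$ where $|w|\le\delta$. So we obtain the following.

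\begin{cor}\label{trace}
If $u$ is as in Proposition \ref{nlinear}, then
\[
\delta^{-2n}\int_{|w|\le\delta}\int_{|z|\le1}|u(z,w)|^n\,dz\,dw\lesssim\Big(\log\frac1\delta\Big)^n\int_\Omega\M(\cH u).
\]
\end{cor}

\section{Maximal estimates for complex lines}

\subsection{The Nikodym maximal function}
We first prove the part of Theorem \ref{main} which concerns $\cN_\delta$. The estimate for $\cK_\delta$ will follow from it by rescaling.

\begin{prop}\label{nik}
For $0<\delta\le1/2$ we have $\|\cN_\delta f\|_n\lesssim(\log1/\delta)^2\|f\|_n$.
\end{prop}

Fix a smooth function $0\le\eta\le1$ on $\C^n$ which is supported in $B(0,3)$ and equals $1$ on $B(0,2)$. We write
\[
f_\delta(z)=\delta^{-2n}\int f(y)\,\eta\Big(\frac{z-y}\delta\Big)dy .
\]
We need two lemmas. The first produces the plurisubharmonic function.

\begin{lemma}\label{potential}
Let $f\ge0$ be supported in $B(0,3)$, with $0<\|f\|_n<\infty$. Then there is a nonpositive plurisubharmonic $u\in C^\infty(\overline\Omega)$, vanishing on $\partial\Omega$, such that
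\begin{equation}\label{mass}
\int_\Omega\M(\cH u)\lesssim\|f\|_n^n
\end{equation}
and
\begin{equation}\label{below}
-u(z,w)\ge f_\delta(z)\qquad\text{for }(z,w)\in\Omega\text{ with }|w|\le2\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi(z,w)=-f_\delta(z)\eta(w/\delta)$. This is a smooth nonpositive function with compact support in $\Omega$. The function $\widetilde\eta=\eta(\cdot/2)$ equals $1$ on the support of $\eta$, so the derivatives of $\eta$ of order at most two are $O(\widetilde\eta)$. Define $\widetilde f_\delta$ in the same way as $f_\delta$, with $\widetilde\eta$ in place of $\eta$. Then, for some $C_0=C_0(n)$,
\[
\|\cH\psi\|\le\|D^2\psi\|<\Lambda(z,w):=C_0\delta^{-2}\widetilde f_\delta(z)\,\widetilde\eta(w/\delta)+\|f\|_n .
\]
The function $\Lambda$ is smooth and strictly positive. Let $u$ be given by Theorem \ref{alesker} with $F=\Lambda^n$. Since $\int\widetilde\eta(w/\delta)^ndw\lesssim\delta^{2n}$ and $\|\widetilde f_\delta\|_n\lesssim\|f\|_n$, we have \eqref{mass}.

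We claim that $u\le\psi$. This gives both $u\le0$ and \eqref{below}. Both functions vanish on $\partial\Omega$, so if the claim fails, $u-\psi$ attains its maximum at an interior point. At that point $D^2u\le D^2\psi$, and hence $0\le\cH u\le\cH\psi$. All eigenvalues of $\cH u$ then lie in $[0,\Lambda)$. So $\M(\cH u)<\Lambda^n$ at that point, which is a contradiction.
\end{proof}

The second lemma concerns a single quaternionic line.

\begin{lemma}\label{oneline}
Let $h\ge0$ be smooth and superharmonic on a neighborhood of the closed ball of radius $3$ about the origin in $\C_\zeta\times\C_\sigma$. Then
\[
\delta^{-2}\int_{|\sigma|\le\delta}\int_{|\zeta|\le1}h(\zeta,\sigma)\,d\zeta\,d\sigma\lesssim\Big(\log\frac1\delta\Big)h(0,0).
\]
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a smooth function on $\C$ which equals $1$ on the unit disc and is supported in the disc of radius $2$. Set
\[
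\Phi(\zeta,\sigma)=\chi(\zeta)\chi(\sigma)\log\big(1+|\sigma|^2/\delta^2\big).
\]
Then $\Phi\ge0$ is smooth and is supported in the ball $B$ of radius $3$. On the support of $\Phi$ the logarithm is $O(\log1/\delta)$. Its gradient is $O(1)$ on the support of $\nabla\chi(\sigma)$, where $|\sigma|\ge1$. Therefore
\[
\Delta\Phi\ge\chi(\zeta)\chi(\sigma)\frac{4\delta^2}{(\delta^2+|\sigma|^2)^2}-C\Big(\log\frac1\delta\Big)\mathbf 1_B .
\]
The first term on the right is nonnegative, and it is at least $\delta^{-2}$ if $|\zeta|\le1$ and $|\sigma|\le\delta$. Since $h\ge0$ and $\int h\,\Delta\Phi=\int\Phi\,\Delta h\le0$, the quantity to be estimated is at most $C\log(1/\delta)\int_Bh$. Finally, $\int_Bh\le|B|\,h(0,0)$ by the mean value inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nik}]
We have $T_\delta(z,v)\subset B(z,2)$. Covering $\C^n$ by boundedly overlapping unit balls and translating, we see that it suffices to bound $\|\cN_\delta f\|_{L^n(B(0,1))}$ for $f$ as in Lemma \ref{potential}. Let $u$ be the function given by that lemma.

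Fix $|z|\le1$, $|w|\le\delta$ and a unit vector $v\in\C^n$. For each $y\in T_\delta(z,v)$, the set of $\zeta$ in the unit disc with $|z+\zeta v-y|\le2\delta$ has area $\gtrsim\delta^2$. So, by Fubini's theorem,
\begin{equation}\label{tube}
\frac1{|T_\delta(z,v)|}\int_{T_\delta(z,v)}f\lesssim\int_{|\zeta|\le1}f_\delta(z+\zeta v)\,d\zeta .
\end{equation}
Consider
\[
h(\zeta,\sigma)=-u(z+\zeta v,\,w+\sigma\overline v).
\]
This function is defined and nonnegative on the ball of radius $4$, and it is superharmonic by \eqref{line}. If $|\sigma|\le\delta$, then $|w+\sigma\overline v|\le2\delta$, and \eqref{below} gives $h(\zeta,\sigma)\ge f_\delta(z+\zeta v)$. By Lemma \ref{oneline}, the right hand side of \eqref{tube} is therefore $\lesssim\log(1/\delta)\,|u(z,w)|$. This bound does not depend on $v$. Hence
\[
\cN_\delta f(z)\lesssim\Big(\log\frac1\delta\Big)|u(z,w)|,\qquad|z|\le1,\quad|w|\le\delta .
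\]
We take $n$-th powers, integrate in $z$ and average in $w$. By Corollary \ref{trace} and \eqref{mass},
\[
\int_{|z|\le1}(\cN_\delta f)^n\lesssim\Big(\log\frac1\delta\Big)^{2n}\int_\Omega\M(\cH u)\lesssim\Big(\log\frac1\delta\Big)^{2n}\|f\|_n^n .\qedhere
\]
\end{proof}

\subsection{The Kakeya maximal function}
Seen from far away, a direction is a point. This allows us to pass from $\cN_\delta$ to $\cK_\delta$ at the cost of replacing $\delta$ by $\delta^2$, as was done for real lines by Tao \cite{T}.

\begin{proof}[Proof of Theorem \ref{main}]
It remains to bound $\cK_\delta$. If $\delta>1/100$, H\"older's inequality suffices, so let $\delta\le1/100$. Take a maximal $1$-separated set $\{a_j\}\subset\C^n$. Every tube lies in some $B(a_j,3)$, so
\[
(\cK_\delta f)^n\le\sum_j\big(\cK_\delta(f\mathbf 1_{B(a_j,3)})\big)^n.
\]
These balls overlap boundedly. Thus we may assume that $f\ge0$ is supported in $B(0,3)$. Set
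\[
R=3/\delta,\qquad\delta'=11\delta/R,\qquad g(z)=f(Rz).
\]

Suppose that $T=T_\delta(a,v)$ meets $B(0,3)$, so that $|a|\le5$. For $r\in[1/3,2/3]$, let $b=Rrv$ and $v'=(b-a)/|b-a|$. Then $|v'-v|\le2|a|/|b|\le10\delta$. Hence every point of $T$ is within $11\delta$ of the line $a+\C v'=b+\C v'$. It is also within $2/\delta+7\le R$ of $b$. This means that
\[
T\subset R\cdot T_{\delta'}(rv,v').
\]
The set on the right has volume $\sim R^2|T|$. It follows that
\[
\cK_\delta f(v)\lesssim R^2\,\cN_{\delta'}g(rv),\qquad 1/3\le r\le2/3 .
\]
We integrate the $n$-th power in $r$ and $v$ and use Proposition \ref{nik}. Since $\delta'\sim\delta^2$ and $\|g\|_n=R^{-2}\|f\|_n$, we get
\[
\|\cK_\delta f\|_n\lesssim R^2\|\cN_{\delta'}g\|_n\lesssim\Big(\log\frac1\delta\Big)^2\|f\|_n .\qedhere
\]
\end{proof}

\begin{remark}\label{logrmk}
For $f(z)=|z|^{-2}\mathbf 1_{\{\delta<|z|<1\}}$ we have $\cK_\delta f\gtrsim\log(1/\delta)$ and $\|f\|_n^n\sim\log(1/\delta)$. So the best power of the logarithm for $\cK_\delta$ lies between $1-1/n$ and $2$.
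\end{remark}

\begin{remark}
The complex estimate contains the real one. Indeed, apply Proposition \ref{nik} to $f(z)=g(\Re z)\mathbf 1_{\{|\Im z|\le3\}}$ and use only real vectors $v$. This gives the Nikodym maximal estimate on $L^n(\R^n)$.

The complex estimate also has a near extremal which comes from the subfield $\R$. Let $f$ be the characteristic function of the $\delta$-neighborhood of $\R^n\cap B(0,3)$. A point $x+iy$ with $y\ne0$ lies on the line $x+\C y$, which meets $\R^n$ in a real line. So $\cN_\delta f\gtrsim\delta$ on $B(0,1/2)$, while $\|f\|_n\sim\delta$.
\end{remark}

\subsection{Normals to complex hypersurfaces}
Let $D\subset\C^{n-1}$ be a bounded open set and let $\phi$ be holomorphic near $\overline D$. As in \cite{LL}, let $\mathbf n^\phi(a)$ be the unit vector in the direction of $(\overline{\partial_1\phi(a)},\dots,\overline{\partial_{n-1}\phi(a)},-1)$. The normal plane to the graph of $\phi$ is the complex line $\C\,\mathbf n^\phi(a)$. If the complex Hessian of $\phi$ is degenerate, these lines fill out fewer directions. We handle this by splitting off the extra variables, much as the $k$-linear estimates with $k<n$ are handled in \cite{LL}.

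\begin{cor}\label{normals}
Let $1\le m\le n-1$, and suppose that $(\partial_j\partial_k\phi)$ has rank at least $m$ on $\overline D$. Then, with $p=m+1$,
\[
\|(\cK_\delta f)\circ\mathbf n^\phi\|_{L^p(D)}\le C_{\phi,D}\,\delta^{-\frac{2(n-m-1)}p}\Big(\log\frac1\delta\Big)^2\|f\|_p .
\]
\end{cor}

\begin{proof}
By compactness it suffices to work on a small closed ball. After permuting the first $n-1$ coordinates, we may assume that $(\partial_1\phi,\dots,\partial_m\phi)$ is a submersion on it. Let $\pi:\C^n\to\C^{m+1}$ keep the coordinates $1,\dots,m$ and $n$. Then $|\pi\mathbf n^\phi|\gtrsim1$, and the map $a\mapsto\C\,\pi\mathbf n^\phi(a)$ sends Lebesgue measure on the ball to a measure with bounded density on $\C P^m$.

Let $T$ be a tube with direction $\mathbf n^\phi(a)$. The fibers of $\pi$ meet $T$ in sets of diameter $O(\delta)$, and $\pi T$ is covered by $O(1)$ tubes of radius $\delta$ in $\C^{m+1}$ parallel to $\pi\mathbf n^\phi(a)$. Let $g(y)$ be the $L^p$ norm of $f$ on $\pi^{-1}(y)$. H\"older's inequality on each fiber gives
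\[
\frac1{|T|}\int_T|f|\lesssim\delta^{-\frac{2(n-m-1)}p}\,\cK_\delta g\Big(\frac{\pi\mathbf n^\phi(a)}{|\pi\mathbf n^\phi(a)|}\Big).
\]
Since $\|g\|_p=\|f\|_p$, the result follows from Theorem \ref{main} in $\C^{m+1}$.
\end{proof}

Suppose the rank is identically $m$. Then interpolation with the trivial $L^1$ and $L^\infty$ bounds gives the optimal power of $\delta$ on every $L^p$. To see this, test on a $\delta$-ball when $p\le m+1$. When $p\ge m+1$, test on the union of the tubes $T_\delta(0,\mathbf n^\phi(a))$, which has measure $\lesssim\delta^{2(n-m-1)}$.

\subsection{Complex $k$-planes}
Let $G(n,k)$ be the Grassmannian of complex $k$-dimensional subspaces of $\C^n$, with its invariant probability measure. For $V\in G(n,k)$ we set
\[
\cK^k_\delta f(V)=\sup_a\ \delta^{-2(n-k)}\int_{\operatorname{dist}(z,\,a+V)\le\delta}|f(z)|\,dz .
\]
A $\delta$-ball shows that a bound $C_\epsilon\delta^{-\epsilon}$ on $L^p$ requires $p\ge n/k$. The usual iteration of X-ray transforms gives this exponent.

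\begin{cor}\label{kplanes}
Let $1\le k\le n-1$. If $f$ is supported in $B(0,R)$, then
\[
\|\cK^k_\delta f\|_{L^{n-k+1}(G(n,k))}\le C_{n,R}\Big(\log\frac1\delta\Big)^{2k}\|f\|_{n/k}.
\]
\end{cor}

\begin{proof}
We use induction on $k$ and allow the constants to depend on $R$. The case $k=1$ follows from Theorem \ref{main}, since $\cK^1_\delta f(\C v)\lesssim\cK_\delta f(v)$. Let $k\ge2$. For a unit vector $v$ set
\[
X_vf(y)=\int_\C f_\delta(y+\zeta v)\,d\zeta,\qquad y\in(\C v)^\perp,
\]
and identify $(\C v)^\perp$ with $\C^{n-1}$ by a unitary map depending measurably on $v$. We have $\|X_vf\|_1\lesssim\|f\|_1$ and $\|X_vf\|_\infty\lesssim\cK_\delta f(v)$. Thus $X$ maps $L^1$ to $L^\infty_vL^1_y$ with bounded norm, and $L^n$ to $L^n_vL^\infty_y$ with norm $O((\log1/\delta)^2)$. Interpolation of mixed norms \cite{BP} with $\theta=\frac{n-k}{n-1}$ gives
\begin{equation}\label{xray}
\big\|\,\|X_vf\|_{\frac{n-1}{k-1}}\big\|_{L^{n/\theta}(S^{2n-1})}\lesssim\Big(\log\frac1\delta\Big)^2\|f\|_{n/k}.
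\end{equation}

We may assume $f\ge0$. If $V=\C v\oplus V'$ with $V'\subset(\C v)^\perp$, then by Fubini's theorem
\[
\cK^k_\delta f(V)\lesssim\cK^k_\delta f_\delta(V)=\cK^{k-1}_\delta(X_vf)(V').
\]
When $v$ and $V'$ are uniformly distributed, so is $V$. We take the $L^{n-k+1}$ norm in $V'$ and apply the induction hypothesis in $\C^{n-1}$. Then we take the same norm in $v$ and apply \eqref{xray}, noting that $n-k+1\le n/\theta$.
\end{proof}

\end{document}
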